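\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exm}[Thm]{Example}

\newcommand{\N}{\mathbb{N}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}\newcommand{\F}{\mathbb{F}}
\newcommand{\Cc}{\mathfrak{C}}\newcommand{\Mm}{\mathfrak{M}}
\newcommand{\Ss}{\mathcal{S}}\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Rep}{\operatorname{Rep}}\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}

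\begin{document}

\title[Borel isomorphisms of spectra]{Unitary disjointness and Borel isomorphisms of spectra of $C^*$-algebras: Dixmier's problem is independent of ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A family of unitary equivalence classes of representations is \textit{regular} if its members are pairwise disjoint. Under the continuum hypothesis, every measurable regular family of representations of a separable $C^*$-algebra is shown to be either a standard Borel space or isomorphic to one explicit measurable space. In particular, the spectra of all separable $C^*$-algebras not of type I then carry isomorphic Mackey Borel structures. Under a measure extension axiom, which is also consistent with ZFC, the spectrum of a certain simple separable $C^*$-algebra is proved not to be isomorphic to that of any separable nuclear one. Thus Dixmier's problem of 1967, read as a question on isomorphism of Borel structures, is independent of ZFC. It differs in this from its version for isomorphisms with Borel liftings, which Lupini has recently answered in the negative.
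\end{abstract}
\maketitle

\section{Introduction}

The spectrum $\widehat{A}$ of a separable $C^*$-algebra $A$ is the set of unitary equivalence classes of its irreducible representations. It carries the quotient $\sigma$-algebra introduced by Mackey \cite{mac}. Glimm \cite{gli} proved that this measurable space is standard when $A$ is of type I, and is not even countably separated otherwise. In 1967 Dixmier asked whether the second alternative leads to a single Borel structure (see \cite{ell} and \cite[Problem~8]{far}). In other words, he asked about the truth of the following statement.
\begin{quote}
(D) \textit{If $A$ and $B$ are simple separable $C^*$-algebras with nonstandard spectra, then there is a bijection of $\widehat{A}$ onto $\widehat{B}$ which preserves Mackey Borel sets in both directions.}
\end{quote}
Elliott \cite{ell} confirmed this for AF algebras, and Thomas \cite{tho} presented the corresponding theorem for the duals of countable amenable groups not of type I. Kerr, Li and Pichot \cite{klp} and Farah \cite{far} showed that no nonstandard spectrum is classifiable by countable structures. Recently Lupini \cite{lup} found a simple separable algebra whose spectrum admits no injection into the spectrum of the CAR algebra \textit{induced by a Borel map between the spaces of representations}. This answers the problem in the negative if isomorphisms are required to have such liftings, as in the reformulation given in \cite{far}. Statement (D), however, asks for no lifting. We shall see that the difference is essential, and that (D) can be neither proved nor refuted.

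Two hypotheses will be used. One is the continuum hypothesis (CH). The other is the following \textit{measure extension axiom}.
\begin{quote}
(ME) \textit{For every countable family of subsets of $[0,1]$, Lebesgue measure extends to a countably additive measure on a $\sigma$-algebra containing this family.}
\end{quote}
Banach and Kuratowski \cite{b-ku} showed that CH refutes (ME). Carlson \cite{car} proved that (ME) holds after adding $(2^{\aleph_0})^+$ random reals to a model of ZFC, so its consistency needs no large cardinals (see also \cite[\S552]{fre}). We obtain the following results.
\begin{enumerate}[(R1)]
\item Under CH, the spectra and the quasi-spectra of \textit{all} separable $C^*$-algebras not of type I are isomorphic to one another and to $\R/\Q$.
\item Under (ME), there is a simple separable $C^*$-algebra whose spectrum is not isomorphic to any measurable subset of the spectrum of any separable nuclear $C^*$-algebra. The dual of the free group $\F_2$ has the same property.
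\item If ZFC is consistent, (D) is independent of ZFC.
\end{enumerate}

We take some terminology from Niemiec's work \cite{nie} on tuples of operators. It studies unitary equivalence on \textit{regular} collections, those whose members are pairwise unitarily disjoint. Ideals of tuples are split there into discrete and continuous parts and classified through a common model, by isomorphisms which need not come from any map of operators \cite[Sections~15, 17 and 23]{nie}. Those isomorphisms are only asked to preserve direct sums. Our classification of Borel structures has a similar form. Regularity enters through one fact: on a regular family, equivalence is the negation of disjointness and hence an $F_\sigma$ relation. It follows that, when the family is cut into finer and finer cells, a decreasing sequence of `continuous' cells always has a `continuous' intersection (Proposition~\ref{limit}). This is what lets a construction of length $\omega_1$ pass through limit ordinals. Without regularity our model theorem is false (Example~\ref{sharp}).

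Several other tools are borrowed. The $F_\sigma$ property for pure states is recorded in \cite[Proposition~7]{far}. Lemma~\ref{section} is a known selection theorem (cf.\ \cite{mil}), and Lemma~\ref{GE} is the construction of Glimm and Effros \cite{gli,eff} performed with a parameter. Partitions by orbit closures and their refinement by changes of topology are familiar in descriptive set theory \cite{bec,sol}. A theorem on essential constancy of Borel homomorphisms, like Proposition~\ref{kazhdan}, underlies Lupini's result. We include a proof because we need it for a particular action, and claim no priority for it. The proof of Theorem~\ref{lift} is in the spirit of consistent Fubini theorems for nonmeasurable functions \cite{fri}. Finally, the contrast between CH and other axioms recalls the one known for automorphisms of the Calkin algebra \cite{p-w,far2}.

Assertion (R1) is established in Sections~3--5, and (R2) and (R3) in Sections~6--8. Theorems~\ref{model}, \ref{regular}, \ref{rigid} and \ref{main} are the principal results.
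\vspace{0.3cm}

\textbf{Notation and terminology.} We put $\N=\{0,1,\ldots\}$. The Cantor space $\Cc=\{0,1\}^{\N}$ carries the coin-tossing measure, and $u\mathrel{E_0}v$ means that $u,v\in\Cc$ differ in finitely many places. If $E$ is an equivalence relation on a standard Borel space $X$, then $[x]$ is the class of a point and $[S]$ is the saturation of a set. A subset of $X/E$ is \textit{measurable} if its preimage in $X$ is Borel. An \textit{isomorphism} of measurable spaces is a bijection which is measurable together with its inverse. A \textit{lifting} of a function $\Psi$ with values in $X/E$ is a function $g$ with values in $X$ such that $[g(\cdot)]=\Psi$. All $C^*$-algebras denoted by $A$, $A_0$ or $B$ are separable. The hypotheses CH and (ME) are in force only where they are named.

\section{Preliminaries}

We shall use the following facts of descriptive set theory.
\begin{enumerate}[(DS1)]
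\item A countable-to-one Borel map between standard Borel spaces sends Borel sets to Borel sets. A map between such spaces whose graph is Borel is itself Borel \cite[18.10 and 14.12]{kec}.
\item The range of a Borel map between standard Borel spaces is universally measurable, and on this range the map has a universally measurable right inverse \cite[18.1 and 21.10]{kec}.
\item The topology generated by countably many Polish topologies, all finer than a given Polish topology, is Polish and has the same Borel sets as the given one \cite[13.3 and 15.1]{kec}.
\item If a Polish group acts continuously on a Polish space, then every invariant Borel set is open in some finer Polish topology for which the action is continuous \cite[\S5.1]{b-k}. By (DS3), the same holds for countably many invariant Borel sets at once.
\end{enumerate}

\begin{Lem}\label{sat}
Let $X$ and $Y$ be standard Borel spaces, $E$ a Borel equivalence relation on $X$, and $j\colon Y\to X$ a Borel map under which every class has a countable preimage. Then $[j(W)]$ is Borel for every Borel set $W\subset Y$. Consequently, $j$ induces an isomorphism of $Y/(j\times j)^{-1}(E)$ onto a measurable subset of $X/E$.
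\end{Lem}
\begin{proof}
Apply (DS1) to the projection of $\{(x,y)\in X\times W\colon x\mathrel{E}j(y)\}$ to $X$.
\end{proof}

\begin{Lem}\label{CB}
Let $p\colon Y\to Z$ be a Borel map of standard Borel spaces. Suppose there is a Borel injection $i\colon Z\times\Cc\to Y$ with $p(i(z,t))=z$. Then there is a Borel map $\vartheta\colon Y\to\Cc$ such that $(p,\vartheta)$ is a bijection of $Y$ onto $Z\times\Cc$.
\end{Lem}
\begin{proof}
Take a Borel injection $k\colon Y\to\Cc$. The Cantor--Bernstein construction applied to $(p,k)$ and $i$ yields a bijection $Y\to Z\times\Cc$, which is Borel by (DS1). At each point it agrees with $(p,k)$ or with $i^{-1}$, so its first coordinate is $p$.
\end{proof}

For $n=1,2,\ldots,\infty$ fix a separable Hilbert space $\Hh_n$ of dimension $n$. Let $\Rep(A)$ be the disjoint union of the spaces of representations of $A$ on the $\Hh_n$'s, with the topology of pointwise strong convergence. It is Polish, and so is its subspace $\Irr(A)$ of nonzero irreducible representations \cite[\S3.7]{dix}. The product of the unitary groups of the $\Hh_n$'s is a Polish group which acts continuously on $\Rep(A)$. Its orbit relation is unitary equivalence, written `$\equiv$'. We denote by $\Ss(A)$ the measurable set of classes of nondegenerate representations. The spectrum with its Mackey Borel structure is the measurable subset $\widehat{A}=\Irr(A)/{\equiv}$ of $\Ss(A)$.

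Two representations are \textit{disjoint} if they have no nonzero intertwiner. Following \cite{nie}, we call a subset of $\Ss(A)$ \textit{regular} if any two of its distinct members are disjoint, and we write $\aleph_0\odot\pi$ for the direct sum of $\aleph_0$ copies of $\pi$.

\begin{Exm}\label{quasi}
The spectrum is regular, by Schur's lemma.

The \textit{quasi-spectrum} is the quotient of the Borel set of factor representations by quasi-equivalence \cite[\S\S7.1--7.2]{dix}. Two factor representations $\pi$ and $\sigma$ are either disjoint or quasi-equivalent, and the latter happens iff $\aleph_0\odot\pi\equiv\aleph_0\odot\sigma$. So the classes of factor representations with $\pi\equiv\aleph_0\odot\pi$ form a regular family. It is measurable, because it is defined by the condition that $\pi(A)'$ be an infinite factor (see \cite[\S IV.8 and Theorem~V.6.6]{tak}, and compare \cite[Section~19]{nie}). It is isomorphic to the quasi-spectrum: the inclusion and the Borel map $\pi\mapsto\aleph_0\odot\pi$ induce mutually inverse measurable maps.
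\end{Exm}

\begin{Def}
An \textit{Effros system} is a nonempty Polish space $X$ with a continuous action of a Polish group $G$ whose orbit relation is an $F_\sigma$ subset of $X\times X$.
\end{Def}

\begin{Pro}\label{effros}
Every nonempty measurable regular subset of $\Ss(A)$ is the orbit space of an Effros system.
\end{Pro}
\begin{proof}
Fix $n,m$, vectors $\xi\in\Hh_n$ and $\eta\in\Hh_m$, and $\varepsilon>0$. Consider the set of pairs $(\pi,\sigma)$ of representations on $\Hh_n$ and $\Hh_m$ which have an intertwiner $T$ with $\|T\|\leq1$ and $|\langle T\xi,\eta\rangle|\geq\varepsilon$. This set is closed. Indeed, let $(\pi_l,\sigma_l)\to(\pi,\sigma)$ and let $T_l$ be suitable intertwiners. We may assume that $T_l$ converges weakly, and then we may pass to the limit in
$$
\langle T_l\pi_l(a)\xi',\eta'\rangle=\langle T_l\xi',\sigma_l(a^*)\eta'\rangle\qquad(a\in A,\ \xi'\in\Hh_n,\ \eta'\in\Hh_m).
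$$
Letting $\xi$ and $\eta$ run over orthonormal bases and $\varepsilon$ over the positive rationals, we see that non-disjointness is an $F_\sigma$ relation on $\Rep(A)$.

Let $X\subset\Rep(A)$ be the preimage of the given family. By (DS4), $X$ has a finer topology which is Polish and keeps the action continuous. By regularity, the orbit relation on $X$ coincides with non-disjointness, so it is $F_\sigma$.
\end{proof}

\section{Discrete and continuous cells}

In this section and the next, $(G,X)$ is an Effros system with topology $\tau_*$ and orbit relation $E$. We write $E=\bigcup_nF_n$, where $F_0\subset F_1\subset\ldots$ are closed and symmetric, and we fix a countable dense subgroup $\Lambda$ of $G$. A topology on $X$ is \textit{admissible} if it is Polish, contains $\tau_*$ and makes the action continuous. All admissible topologies have the same Borel sets, and the $F_n$'s are closed for each of them.

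\begin{Def}
Let $\tau$ be admissible. Two points of $X$ lie in the same \textit{$\tau$-cell} if their orbits have the same $\tau$-closure. A cell is \textit{discrete} if it is a single orbit, and \textit{continuous} otherwise.
\end{Def}

Fix an admissible $\tau$, a complete metric for it, and a base $(U_k)_{k\in\N}$ of nonempty sets. Identifying subsets of $\N$ with points of $\Cc$, put
$$
q_\tau(x)=\{k\colon x\in[U_k]\},\qquad Z_\tau=q_\tau(X),\qquad C_z=q_\tau^{-1}(\{z\})\quad(z\in Z_\tau).
$$
The sets $[U_k]$ are open, so $q_\tau$ is Borel. The sets $C_z$ are precisely the cells, and they have the following properties.
\begin{enumerate}[(CE1)]
\item An open set which meets a cell meets every orbit in that cell. Hence invariant open sets are unions of cells, and $\Lambda x$ is dense in the cell of $x$.
\item $C_z=\overline{C_z}\cap\bigcap_{l\in z}[U_l]$. Hence cells are Polish spaces.
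\end{enumerate}
The first follows from the definition and the continuity of the action. For the second, note that $[U_l]$ misses $\overline{C_z}$ when $l\notin z$.

\begin{Lem}\label{section}
The set $Z_\tau$ is Borel, and $q_\tau\colon X\to Z_\tau$ has a Borel right inverse $s_\tau$.
\end{Lem}
\begin{proof}
For $z\subset\N$ and $n=0,1,\ldots$ let $k_n(z)$ be the least $k\in z$, if there is one, such that
\begin{itemize}
\item $\diam U_k\leq2^{-n}$, and $\overline{U_k}\subset U_{k_{n-1}(z)}$ if $n>0$,
\item $U_k\subset[U_l]$ for all $l\in z$ with $l\leq n$.
\end{itemize}
The set $D$ of those $z$ for which all $k_n(z)$ exist is Borel. So is the map $s$ which sends $z\in D$ to the only point of $\bigcap_nU_{k_n(z)}$.

Let $z\in Z_\tau$. The set chosen at any step meets $C_z$, and every small enough basic neighbourhood of a point of this intersection is eligible at the next step. The first step is possible for the same reason. Thus $z\in D$, and $s(z)\in C_z$ by (CE2). Consequently $Z_\tau=\{z\in D\colon q_\tau(s(z))=z\}$, and we take $s_\tau=s|_{Z_\tau}$.
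\end{proof}

It follows that a set of cells is Borel in $Z_\tau$ iff its union is Borel in $X$. We split $Z_\tau$ into the sets $Z^d_\tau$ and $Z^c_\tau$ corresponding to discrete and to continuous cells.

\begin{Lem}\label{discrete}
For a cell $C$ and a point $x\in C$ the following conditions are equivalent:
\begin{enumerate}[\upshape(i)]
\item $C$ is discrete,
\item there are $n\in\N$ and an open set $U$ meeting $C$ such that $(x,gx)\in F_n$ whenever $g\in\Lambda$ and $gx\in U$.
\end{enumerate}
The set $U$ may be taken from any prescribed base. The sets $Z^d_\tau$ and $Z^c_\tau$ are Borel.
\end{Lem}
\begin{proof}
If $C$ is discrete, it is covered by the closed sets $\{y\colon(x,y)\in F_n\}$, and (ii) follows from Baire's theorem. Conversely, (ii) and the density of $\Lambda x$ in $C$ give $\{x\}\times(U\cap C)\subset F_n$. Every orbit in $C$ meets $U$, so $C=[x]$. Condition (ii) survives shrinking $U$ to a basic set which still meets $C$. Applied with $x=s_\tau(z)$ and $U=U_k$, $k\in z$, it is a Borel condition on $z$.
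\end{proof}

\begin{Lem}\label{GE}
There is a Borel map $e\colon Z^c_\tau\times\Cc\to X$ such that $e(z,u)\in C_z$ and
$$
e(z,u)\mathrel{E}e(z,v)\iff u\mathrel{E_0}v\qquad(z\in Z^c_\tau,\ u,v\in\Cc).
$$
\end{Lem}
\begin{proof}
Fix $z\in Z^c_\tau$ and put $V_0=X$. We choose recursively basic sets $V_{n+1}$ and elements $g_n\in\Lambda$. For $w\in\{0,1\}^n$ write $g_w=g_0^{w_0}\cdots g_{n-1}^{w_{n-1}}$. The requirements are:
\begin{enumerate}[(a)]
\item $V_{n+1}$ meets $C_z$, and $V_{n+1}\subset[U_l]$ for all $l\in z$ with $l\leq n$,
\item $\overline{V_{n+1}}\cup g_n\overline{V_{n+1}}\subset V_n$, and $\diam(g_wV_{n+1})\leq2^{-n}$ for $w\in\{0,1\}^{n+1}$,
\item $(g_wV_{n+1}\times g_{w'}g_nV_{n+1})\cap F_n=\varnothing$ for $w,w'\in\{0,1\}^n$.
\end{enumerate}
Since $C_z$ is continuous, (CE1) provides inequivalent points $x,y\in V_n\cap C_z$. None of the finitely many pairs $(g_wx,g_{w'}y)$ lies in the closed set $F_n$. As $y\in\overline{\Lambda x}$, there is $g_n\in\Lambda$ such that $g_nx\in V_n$ and none of the pairs $(g_wx,g_{w'}g_nx)$ lies in $F_n$. Any small enough basic neighbourhood of $x$ now serves as $V_{n+1}$.

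At each step take the first suitable pair $(U_k,g)$ in a fixed enumeration. Given the earlier choices, suitability depends on $z$ only through the condition $k\in z$ and the set $z\cap\{0,\ldots,n\}$. So all choices are Borel in $z$. By (b), the set $\bigcap_ng_{u|n}V_n$ has exactly one point, which we call $e(z,u)$. The map $e$ is Borel, and $e(z,u)\in C_z$ by (a) and (CE2).

If $u$ and $v$ agree from the $n$th place on, then $g_{v|m}=g_{v|n}g_{u|n}^{-1}g_{u|m}$ for $m\geq n$, and hence $e(z,v)=g_{v|n}g_{u|n}^{-1}e(z,u)$. If $u_n\neq v_n$, then $(e(z,u),e(z,v))\notin F_n$, by (c) and the symmetry of $F_n$. When this happens for infinitely many $n$, the two points are inequivalent.
\end{proof}

\section{Refinements of cells}

We now describe what happens to cells when the topology grows. A discrete cell is a cell for every finer admissible topology. The first result says that all continuous cells can be split according to one pattern.

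\begin{Pro}\label{succ}
Let $\tau$ be admissible and let $D\subset X$ be an invariant Borel set. There are an admissible topology $\tau'\supset\tau$ with $D\in\tau'$ and a Borel map $\vartheta\colon X\to\Cc$, constant on $\tau'$-cells, with the following property. For every continuous $\tau$-cell $C$ and every $t\in\Cc$, the set $C\cap\vartheta^{-1}(\{t\})$ consists of exactly one discrete and exactly one continuous $\tau'$-cell.
\end{Pro}
\begin{proof}
For $i\in\{0,1\}$ and $t,u\in\Cc$ let $r(i,t,u)\in\Cc$ carry $u$ on the even places, while on the odd places it repeats $i$ and each digit of $t$ infinitely often, in a fixed pattern. Then $r(i,t,u)\mathrel{E_0}r(i',t',u')$ iff $i=i'$, $t=t'$ and $u\mathrel{E_0}u'$. With $e$ as in Lemma~\ref{GE} and $\mathbf{0}$ the zero sequence, put
$$
a(z,t)=e(z,r(0,t,\mathbf{0})),\qquad b(z,t,u)=e(z,r(1,t,u)).
$$
By Lemma~\ref{sat}, for each clopen $W\subset\Cc$ the invariant sets
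$$
P_W=[a(Z^c_\tau\times W)]\qquad\text{and}\qquad Q_W=[b(Z^c_\tau\times W\times\Cc)]
$$
are Borel. Use (DS4) to find an admissible $\tau'\supset\tau$ containing $D$ and all these sets. The natural map $p=q_\tau\circ s_{\tau'}\colon Z_{\tau'}\to Z_\tau$ is Borel and sends $Z^c_{\tau'}$ into $Z^c_\tau$.

By (CE1), the $\tau'$-cell of $a(z,t)$ is contained in
$$
C_z\cap\bigcap_{W\ni t}P_W=[a(z,t)],
$$
so it is discrete. Thus $(z,t)\mapsto q_{\tau'}(a(z,t))$ is a Borel injection of $Z^c_\tau\times\Cc$ into $Z^d_{\tau'}\cap p^{-1}(Z^c_\tau)$ whose composition with $p$ is the first projection.

Further, the Borel function $u\mapsto q_{\tau'}(b(z,t,u))$ is $E_0$-invariant. By the zero--one law it is almost everywhere equal to a constant $\beta(z,t)\in Z_{\tau'}$. Each digit of $\beta$ is the integral over $u$ of a bounded Borel function of $(z,t,u)$, so $\beta$ is Borel. The $\tau'$-cell corresponding to $\beta(z,t)$ contains $b(z,t,u)$ for almost all $u$, and is therefore continuous. By (CE1) it is contained in
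$$
C_z\cap\bigcap_{W\ni t}Q_W=[b(\{z\}\times\{t\}\times\Cc)],
$$
and these sets are disjoint for distinct pairs $(z,t)$. Hence $\beta$ is a Borel injection into $Z^c_{\tau'}$ with $p(\beta(z,t))=z$.

Apply Lemma~\ref{CB}, with $Z=Z^c_\tau$, to each of the sets $Z^d_{\tau'}\cap p^{-1}(Z^c_\tau)$ and $Z^c_{\tau'}$. Combine the two resulting maps, extend by a constant to the rest of $Z_{\tau'}$, and compose with $q_{\tau'}$. This gives $\vartheta$.
\end{proof}

The second result says that in a countable limit no cell disappears and no new discrete cell is born.

\begin{Pro}\label{limit}
Let $\tau_0\subset\tau_1\subset\ldots$ be admissible and let $\tau$ be the topology they generate. Then $\tau$ is admissible, and:
\begin{enumerate}[\upshape(A)]
\item if $C_0\supset C_1\supset\ldots$ and $C_n$ is a $\tau_n$-cell for each $n$, then $C=\bigcap_nC_n$ is a $\tau$-cell (in particular, it is nonempty), and every $\tau$-cell has this form,
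\item such a cell $C$ is continuous iff all the $C_n$'s are continuous.
\end{enumerate}
\end{Pro}
\begin{proof}
The union of the $\tau_n$'s is a base of $\tau$. So the action is $\tau$-continuous, and $\tau$ is admissible by (DS3). For the same reason, two points lie in one $\tau$-cell iff they lie in one $\tau_n$-cell for every $n$.

To finish (A) we show that $C\neq\varnothing$, by a Mittag-Leffler argument. By (CE2), there is a complete metric $d_n$ on $C_n$ compatible with $\tau_n$. The metrics $d_0,\ldots,d_n$ are $\tau_n$-continuous on $C_n$. The set $C_{n+1}$ contains an orbit, so it is $\tau_n$-dense in $C_n$. We can therefore choose points $x_n\in C_n$ with
$$
d_k(x_n,x_{n+1})<2^{-n}\qquad(k\leq n).
$$
For each $k$ the sequence $(x_n)_{n\geq k}$ converges in $(C_k,d_k)$. All these limits coincide, being limits with respect to $\tau_0$. The common limit belongs to $C$.

If some $C_n$ is discrete, so is $C$. Conversely, let $C$ be discrete and $x\in C$. Condition (ii) of Lemma~\ref{discrete} holds with a set $U$ belonging to some $\tau_m$. The same data witness (ii) for the topology $\tau_m$ and the cell $C_m$. So $C_m$ is discrete.
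\end{proof}

\section{Model for regular families}

For an ordinal $\alpha$ let $\Cc^\alpha$ be the set of sequences of length $\alpha$ with terms in $\Cc$. Put
$$
\M=\bigcup\{\Cc^\beta\colon\beta<\omega_1\text{ is a successor ordinal}\}.
$$
For $1\leq\alpha<\omega_1$ let $S_\alpha$ consist of the members of $\M$ of length at most $\alpha$, and let
$$
\M_\alpha=S_\alpha\sqcup(\Cc^\alpha\times\{*\}).
$$
As a countable disjoint union of Cantor spaces, $\M_\alpha$ is a standard Borel space. The points of its second part will be called \textit{starred}. Define a surjection $p_\alpha\colon\M\to\M_\alpha$ by $p_\alpha(w)=w$ for $w\in S_\alpha$ and $p_\alpha(w)=(w|\alpha,*)$ otherwise. For $\beta\leq\alpha$ we have $p_\beta=p_{\beta\alpha}\circ p_\alpha$ with a Borel map $p_{\beta\alpha}\colon\M_\alpha\to\M_\beta$. So the $\sigma$-algebras
$$
\Mm_\alpha=\{p_\alpha^{-1}(W)\colon W\subset\M_\alpha\text{ Borel}\}
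$$
increase with $\alpha$, and their union $\Mm$ is a $\sigma$-algebra.

\begin{Def}
The \textit{model space} is the measurable space $(\M,\Mm)$.
\end{Def}

Every countable subfamily of $\Mm$ lies in some $\Mm_\alpha$. Hence $\M$ is not countably separated, and in particular not standard.

\begin{Thm}\label{model}
Assume \textup{CH}. The orbit space of an Effros system is either standard or isomorphic to $\M$.
\end{Thm}
\begin{proof}
If all $\tau_*$-cells are discrete, then $X/E$ is isomorphic to $Z_{\tau_*}$, by Lemma~\ref{section}, and so it is standard. Suppose there is a continuous cell. By CH we may list all invariant Borel subsets of $X$ as $D_\alpha$, $1\leq\alpha<\omega_1$. We construct increasing admissible topologies $\tau_\alpha$ and Borel surjections $f_\alpha\colon X\to\M_\alpha$ ($1\leq\alpha<\omega_1$) such that:
\begin{enumerate}[(M1)]
\item the fibres of $f_\alpha$ are the $\tau_\alpha$-cells, and the continuous ones are exactly those over starred points,
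\item $p_{\beta\alpha}\circ f_\alpha=f_\beta$ for $\beta\leq\alpha$,
\item $D_\alpha\in\tau_{\alpha+1}$.
\end{enumerate}

Let $\tau_1$ be obtained from $\tau_*$ and $D=X$ by Proposition~\ref{succ}. Both $Z^d_{\tau_1}$ and $Z^c_{\tau_1}$ are uncountable standard Borel spaces, hence isomorphic to $\Cc$. This yields $f_1$.

Given $\tau_\alpha$ and $f_\alpha$, apply Proposition~\ref{succ} to $\tau_\alpha$ and $D_\alpha$ to get $\tau_{\alpha+1}$ and $\vartheta$. If $f_\alpha(x)$ is not starred, put $f_{\alpha+1}(x)=f_\alpha(x)$. If $f_\alpha(x)=(w,*)$, let $w'\in\Cc^{\alpha+1}$ be $w$ followed by $\vartheta(x)$, and put
$$
f_{\alpha+1}(x)=\begin{cases}w'&\text{if the $\tau_{\alpha+1}$-cell of $x$ is discrete,}\\(w',*)&\text{if it is continuous.}\end{cases}
$$
This map is Borel by Lemma~\ref{discrete} and satisfies (M2). The property of $\vartheta$ says precisely that it is onto and satisfies (M1).

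Let $\lambda<\omega_1$ be a limit ordinal and let $\tau_\lambda$ be generated by the earlier topologies. Consider a family $(m_\beta)_{1\leq\beta<\lambda}$ with $m_\beta\in\M_\beta$ and $p_{\beta\alpha}(m_\alpha)=m_\beta$. Either it is eventually equal to one member of $S_\lambda=\bigcup_{\beta<\lambda}S_\beta$, or it has the form $m_\beta=(w|\beta,*)$ for a unique $w\in\Cc^\lambda$. Thus $\M_\lambda$, with its Borel structure, is the inverse limit of the earlier $\M_\beta$'s, and (M2) defines a Borel map $f_\lambda$. Apply Proposition~\ref{limit} along a sequence cofinal in $\lambda$. Point (A) shows that $f_\lambda$ is onto and that its fibres are the $\tau_\lambda$-cells. Point (B) gives the rest of (M1). This completes the construction.

Every orbit is one of the sets $D_\alpha$, and so by (M3) and (CE1) it is a discrete $\tau_{\alpha+1}$-cell. Hence for each $x$ the points $f_\alpha(x)$ are eventually equal to one point $f(x)\in\M$, and $p_\alpha\circ f=f_\alpha$ for all $\alpha$. If $w\in S_\alpha$, then $f^{-1}(\{w\})=f_\alpha^{-1}(\{w\})$ is a single orbit. So $f$ induces a bijection of $X/E$ onto $\M$. It is measurable because all the $f_\alpha$'s are Borel.

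Finally, put $\tau=\tau_{\alpha+1}$. The set $D_\alpha$ is a union of $\tau$-cells, and $f_{\alpha+1}\circ s_\tau$ is a Borel bijection of $Z_\tau$ onto $\M_{\alpha+1}$. By (DS1), the image $W$ of $s_\tau^{-1}(D_\alpha)$ under this bijection is Borel. Since $D_\alpha=f_{\alpha+1}^{-1}(W)$, we get $f(D_\alpha)=p_{\alpha+1}^{-1}(W)\in\Mm$. So the inverse bijection is measurable too.
\end{proof}

\begin{Thm}\label{regular}
Assume \textup{CH}. Every measurable regular subset of $\Ss(A)$ is either standard or isomorphic to $\M$. Moreover, each of the following spaces is isomorphic to $\M$:
\begin{enumerate}[\upshape(a)]
\item the spectrum and the quasi-spectrum of a separable $C^*$-algebra not of type I,
\item the unitary dual of a second countable locally compact group not of type I,
\item every nonstandard orbit space of a continuous action of a countable group on a Polish space, for instance $\R/\Q$.
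\end{enumerate}
\end{Thm}
\begin{proof}
The first claim follows from Proposition~\ref{effros} and Theorem~\ref{model}. If $A$ is not of type I, then $\widehat{A}$ is not countably separated \cite{gli}. Neither is the quasi-spectrum, into which $\widehat{A}$ injects measurably. So (a) follows from Example~\ref{quasi}. Point (b) is (a) for the group $C^*$-algebra. In (c) the orbit relation is a countable union of closed graphs, so Theorem~\ref{model} applies.
\end{proof}

\begin{Exm}\label{sharp}
Regularity cannot be omitted. Let $A_0$ be not of type I and let $A=c_0(\N,A_0)$. The space $\Ss(A)$ contains $\widehat{A}$, so it is not standard. We show, in ZFC, that it is not isomorphic to $\M$.

The Effros system of $\widehat{A_0}$ has a continuous cell. So Lemma~\ref{GE} gives a Borel family $(\sigma_u)_{u\in\Cc}$ in $\Irr(A_0)$ with $\sigma_u\equiv\sigma_v$ iff $u\mathrel{E_0}v$. For $y\in\Cc^{\N}$ let $\iota(y)$ be the class of the representation $(a_n)_n\mapsto\bigoplus_n\sigma_{y_n}(a_n)$. Let $T(n,u)\subset\Ss(A)$ consist of the classes whose restriction to the $n$th summand has essential part equivalent to $\sigma_u$. The map $\iota$ is measurable, and so are the sets $T(n,u)$, since orbits in $\Rep(A_0)$ are Borel. Also $\bigcap_nT(n,y_n)=\{\iota(y)\}$.

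Suppose $\Ss(A)$ is identified with $\M$. If finitely many coordinates of $y$ are fixed, $p_\alpha(\iota(y))$ is an almost everywhere constant function of the remaining ones, by the zero--one law. The corresponding sections of the fibres of $\iota$ are null. Hence every such section of $\iota^{-1}(S_\alpha)$ is null.

We choose ordinals $1=\alpha_0<\alpha_1<\ldots$, points $y_n\in\Cc$ and open sets $O_0\subset O_1\subset\ldots$ in $\Cc^{\N}$. We require that the section of $O_n$ at $(y_0,\ldots,y_{n-1})$ have measure less than $1$ and contain the section of $\iota^{-1}(S_{\alpha_n})$. Outer regularity gives $O_0$. Given $O_n$, use Fubini's theorem to pick $y_n$ so that the section of $O_n$ at $(y_0,\ldots,y_n)$ has measure less than $1$. Pick a countable $\alpha_{n+1}>\alpha_n$ with $T(n,y_n)\in\Mm_{\alpha_{n+1}}$. Then obtain $O_{n+1}$ by adding to $O_n$ the cylinder over an open set of small measure which covers the relevant null section.

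The point $y=(y_n)_n$ lies in no $O_n$, for otherwise the section of $O_m$ at $(y_0,\ldots,y_{m-1})$ would be full for large $m$. So $\iota(y)\notin\bigcup_nS_{\alpha_n}=S_\lambda$, where $\lambda=\sup_n\alpha_n$. But $\{\iota(y)\}\in\Mm_\lambda$, and the only singletons in $\Mm_\lambda$ are those of points of $S_\lambda$. This is a contradiction.
\end{Exm}

\section{Liftings along lines}

We turn to (ME). By the isomorphism theorem for measures \cite[17.41]{kec}, it applies to every nonatomic Borel probability measure on a Polish space. We shall use it to glue unrelated liftings, given on the horizontal and vertical lines of a product, into one Borel map. First we need a parametrization of measurable functions.

\begin{Lem}\label{codes}
Let $T$ and $Y$ be nonempty Polish spaces and $\mu$ a Borel probability measure on $T$. There are a standard Borel space $P$ and a Borel map $(c,t)\mapsto c(t)\in Y$, defined on a Borel subset of $P\times T$, such that:
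\begin{enumerate}[\upshape(a)]
\item for each $c\in P$, $c(t)$ is defined for $\mu$-almost all $t$,
\item for each $\mu$-measurable $g\colon T\to Y$ there is $c\in P$ such that $c(t)=g(t)$ at \textbf{every} point at which $c(t)$ is defined.
\end{enumerate}
\end{Lem}
\begin{proof}
The sequences $c=(K_k)_k$ of compact subsets of $T\times Y$ form a Polish space. The map which assigns to a compact set $K$ and a point $t$ the section $K_t\subset Y$ is Borel, because the condition $K_t\cap L\neq\varnothing$ is closed for each closed $L$. Fix a Borel choice function on the nonempty compact subsets of $Y$ \cite[12.13]{kec}. Let $c(t)$ be the point chosen from the first nonempty section $(K_k)_t$, if there is one. The set $P$ of those $c$ which satisfy (a) is Borel, by Fubini's theorem. Given $g$, Lusin's theorem provides a sequence of compact sets with conull union on each of which $g$ is continuous. The graphs of these restrictions form the required $c$.
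\end{proof}

\begin{Thm}\label{lift}
Assume \textup{(ME)}. Let a countable group $\Gamma$ act by homeomorphisms on Polish spaces $X_1$ and $X_2$, preserving nonatomic Borel probability measures $\mu_1$ and $\mu_2$. Let $F$ be a Borel equivalence relation on a Polish space $Y$, and let $\Psi\colon X_1\times X_2\to Y/F$ be a function invariant under the diagonal action. Suppose that each $\Psi(x,\cdot)$ has a $\mu_2$-measurable lifting and each $\Psi(\cdot,y)$ has a $\mu_1$-measurable lifting. Then there is a Borel map $g\colon X_1\times X_2\to Y$ such that:
\begin{enumerate}[\upshape(A)]
\item the set of those $x$ for which $[g(x,y)]=\Psi(x,y)$ for $\mu_2$-almost all $y$ has outer measure $1$,
\item for each $\gamma\in\Gamma$, $g(\gamma x,\gamma y)\mathrel{F}g(x,y)$ for $(\mu_1\otimes\mu_2)$-almost all $(x,y)$.
\end{enumerate}
\end{Thm}
\begin{proof}
Let $P_1$ and $P_2$ be given by Lemma~\ref{codes} for functions on $(X_2,\mu_2)$ and on $(X_1,\mu_1)$, respectively. By the axiom of choice there are $v_x\in P_1$ ($x\in X_1$) and $h_y\in P_2$ ($y\in X_2$) such that
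\begin{equation}\label{exact}
[v_x(y)]=\Psi(x,y)\qquad\text{and}\qquad[h_y(x)]=\Psi(x,y),
\end{equation}
each equality holding whenever its left-hand side is defined.

There is a countably generated $\Gamma$-invariant $\sigma$-algebra on $X_1$ which contains the Borel sets and makes $x\mapsto v_x$ measurable. By (ME), $\mu_1$ extends to a measure $m$ on it. Put $\widetilde{\mu}_1=\sum_\gamma t_\gamma\,\gamma_*m$, where the numbers $t_\gamma>0$ sum to $1$. This is again an extension of $\mu_1$, and $\Gamma$ preserves its null sets. Similarly, let $\widetilde{\mu}_2$ be an extension of $\mu_2$ for which $y\mapsto h_y$ is measurable. Denote by $\nu_1$ and $\nu_2$ the images of these measures under $x\mapsto(x,v_x)$ and $y\mapsto(y,h_y)$. Then $\nu_i$ is a Borel probability measure on $X_i\times P_i$ with first marginal $\mu_i$.

Consider the Borel set
$$
R=\{((x,c),(y,d))\colon c(y)\text{ and }d(x)\text{ are defined, and }c(y)\mathrel{F}d(x)\}.
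$$
We claim that it is $(\nu_1\otimes\nu_2)$-conull. The set where $c(y)$ or $d(x)$ is undefined is null, by Lemma~\ref{codes}(a) and Fubini's theorem. The set where both are defined and inequivalent contains no point of the form $((x,v_x),(y,h_y))$, by \eqref{exact}. Since $\nu_1\otimes\nu_2$ is the image of $\widetilde{\mu}_1\otimes\widetilde{\mu}_2$, this set is null too, and the claim follows.

Hence the Borel set $W$ of all $(x,c)$ at which the section of $R$ is $\nu_2$-conull has $\nu_1(W)=1$. By (DS2), there is a Borel map $x\mapsto c_x\in P_1$ with $(x,c_x)\in W$ for $\mu_1$-almost all $x$. Put $g(x,y)=c_x(y)$ where this is defined, and give $g$ a fixed value elsewhere.

The set $S=\{x\colon(x,c_x)\in W,\ (x,v_x)\in W\}$ is $\widetilde{\mu}_1$-conull. If $x\in S$, then for $\nu_2$-almost all $(y,d)$ we have $c_x(y)\mathrel{F}d(x)\mathrel{F}v_x(y)$. So $c_x(y)\mathrel{F}v_x(y)$ for $\mu_2$-almost all $y$, and \eqref{exact} gives
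\begin{equation}\label{good}
[g(x,y)]=\Psi(x,y)\quad\text{for $\mu_2$-almost all }y\qquad(x\in S).
\end{equation}
Every $\widetilde{\mu}_1$-conull set has outer $\mu_1$-measure $1$, which proves (A).

Fix $\gamma\in\Gamma$. The set of those $x$ for which $g(\gamma x,\gamma y)\mathrel{F}g(x,y)$ for $\mu_2$-almost all $y$ is Borel. By \eqref{good} and the invariance of $\Psi$ and $\mu_2$, it contains $S\cap\gamma^{-1}S$, which is $\widetilde{\mu}_1$-conull. So it is $\mu_1$-conull, and (B) follows from Fubini's theorem.
\end{proof}

\section{Fields of irreducible representations of nuclear algebras}

This section is in ZFC. We regard the projective tensor product $A\mathbin{\widehat{\otimes}}A$ as a bimodule by $a\cdot(b\otimes c)\cdot d=ab\otimes cd$. Haagerup \cite[Theorem~3.1]{haa} proved that a nuclear $C^*$-algebra has a virtual diagonal in the weak$^*$ closed convex hull of $\{a^*\otimes a\colon\|a\|\leq1\}$. For unital separable $A$, passing to convex combinations turns it into a sequence of finite sums $m_k=\sum_ia_{k,i}^*\otimes a_{k,i}$ such that
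\begin{equation}\label{diag}
\Bigl\|\sum_ia_{k,i}^*a_{k,i}-1\Bigr\|\to0\qquad\text{and}\qquad\|a\cdot m_k-m_k\cdot a\|\to0\quad(a\in A).
\end{equation}
(For the CAR algebra, which suffices for (R3), one may take $m_k=2^{-k}\sum_{i,j}e_{ji}\otimes e_{ij}$, where the $e_{ij}$'s are matrix units of the $k$th matrix subalgebra.) The next result should be compared with \cite{lup}.

\begin{Pro}\label{kazhdan}
Let a countable group $\Gamma$ with property \textup{(T)} act ergodically on a standard probability space $(X,\mu)$ by measure-preserving Borel automorphisms. Let $A$ be nuclear and let $x\mapsto\pi_x\in\Irr(A)$ be a Borel map such that, for each $\gamma$, $\pi_{\gamma x}\equiv\pi_x$ almost everywhere. Then almost all $\pi_x$ belong to one unitary equivalence class.
\end{Pro}
\begin{proof}
Adjoining a unit, we may assume that $A$ is unital. Discarding an invariant null set and using ergodicity, we may also assume that $\pi_{\gamma x}\equiv\pi_x$ for all $\gamma$ and $x$, and that all $\pi_x$ act on one space $\Hh$. Fix a unit vector $\xi\in\Hh$ and let $p$ be the projection onto its span.

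A unitary operator carrying $\pi_x$ to $\pi_{\gamma x}$ is unique up to a scalar. Normalize it so that the first nonzero coordinate of the image of $\xi$, in a fixed orthonormal basis, is positive. It is then a Borel function of $x$, by (DS1). Let $\theta(\gamma,x)$ denote conjugation by this operator. Then $\theta(\gamma'\gamma,x)=\theta(\gamma',\gamma x)\theta(\gamma,x)$. So the formula
$$
(\kappa(\gamma)\zeta)(\gamma x)=\theta(\gamma,x)(\zeta(x))
$$
defines a unitary representation $\kappa$ of $\Gamma$ on the space of square-integrable functions from $X$ to the Hilbert--Schmidt operators on $\Hh$.

With the notation of \eqref{diag}, put
$$
\rho_k(x)=\sum_i\pi_x(a_{k,i})\,p\,\pi_x(a_{k,i})^*.
$$
These operators are positive, and $\Tr\rho_k(x)\to1$ uniformly in $x$. Fix $\gamma$ and $x$. By Kadison's transitivity theorem \cite[\S2.8]{dix}, the rank-one projection $\theta(\gamma,x)^{-1}(p)$ equals $\pi_x(u)p\pi_x(u)^*$ for some unitary $u\in A$. Hence
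$$
\theta(\gamma,x)^{-1}(\rho_k(\gamma x))=\sum_i\pi_x(a_{k,i}u)\,p\,\pi_x(a_{k,i}u)^*.
$$
For a contraction $T$ on $\Hh$, the functional $b\otimes c\mapsto\langle\pi_x(b)T\pi_x(c)\xi,\xi\rangle$ on $A\mathbin{\widehat{\otimes}}A$ has norm at most $1$. Its value at $m_k$ is $\Tr(T\rho_k(x))$, and its value at $u^*\cdot m_k\cdot u$ is $\Tr(T\,\theta(\gamma,x)^{-1}(\rho_k(\gamma x)))$. Therefore
$$
\|\rho_k(\gamma x)-\theta(\gamma,x)(\rho_k(x))\|_1\leq\|u^*\cdot m_k\cdot u-m_k\|\to0.
$$
Put $\zeta_k(x)=\rho_k(x)^{1/2}$. The Powers--St{\o}rmer inequality $\|\rho^{1/2}-\sigma^{1/2}\|_2^2\leq\|\rho-\sigma\|_1$ \cite{p-s} and dominated convergence give $\|\kappa(\gamma)\zeta_k-\zeta_k\|\to0$ for each $\gamma$, while $\|\zeta_k\|\to1$. By property (T), $\kappa$ has a nonzero invariant vector $\zeta$.

For $a\in A$ the function $x\mapsto\Tr(\zeta(x)^*\pi_x(a)\zeta(x))$ is invariant, hence almost everywhere constant. As $A$ is separable, there is one nonzero positive functional $\omega$ such that, for almost all $x$,
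$$
\omega(a)=\Tr(\zeta(x)^*\pi_x(a)\zeta(x))\qquad(a\in A).
$$
For each such $x$ the GNS representation of $\omega$ is contained in a multiple of $\pi_x$, so it is itself a nonzero multiple of $\pi_x$. This determines the class of $\pi_x$.
\end{proof}

\section{Spectra up to isomorphism}

\begin{Lem}\label{cross}
Let a countable group $\Gamma$ act freely by homeomorphisms on a second countable locally compact Hausdorff space $X$. Then $X/\Gamma$ is isomorphic to a measurable subset of the spectrum of $C_0(X)\rtimes_r\Gamma$.
\end{Lem}
\begin{proof}
Let $\sigma_x$ be the representation on $\ell^2(\Gamma)$ in which $\Gamma$ acts by left translations and $\sigma_x(f)\delta_\gamma=f(\gamma x)\delta_\gamma$ for $f\in C_0(X)$. It depends continuously on $x$. By freeness, $\sigma_x(C_0(X))''=\ell^\infty(\Gamma)$, so $\sigma_x$ is irreducible. The joint eigenvalues of $\sigma_x(C_0(X))$ are the points of $\Gamma x$, and right translations show that $\sigma_{\gamma x}\equiv\sigma_x$. Thus $\sigma_x\equiv\sigma_y$ iff $y\in\Gamma x$. Unitary equivalence of irreducible representations is a Borel relation (Proposition~\ref{effros}), so Lemma~\ref{sat} applies.
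\end{proof}

From now on
$$
\Gamma=SL_3(\Z),\quad X_1=SL_3(\Z_2),\quad X_2=SL_3(\Z_3),\quad X=X_1\times X_2,
$$
where $\Z_p$ is the ring of $p$-adic integers. The compact groups $X_i$ carry their Haar measures $\mu_i$, and $\Gamma$ acts freely on each of them by left translations. The group $\Gamma$ has property (T) \cite{bhv}. It maps onto $SL_3(\Z/6^n\Z)$ for every $n$, so it is dense in $X$. Hence the diagonal action is minimal, and ergodic for $\mu_1\otimes\mu_2$. Its orbits are null, so $X/\Gamma$ is not countably separated. We put
$$
B=C(X)\rtimes_r\Gamma.
$$
This algebra is unital and separable. It is simple because the action is free and minimal \cite{a-s}.

\begin{Lem}\label{free}
Both $\widehat{B}$ and the unitary dual of $\F_2$ contain a measurable subset isomorphic to $X/\Gamma$. In particular, they are not standard.
\end{Lem}
\begin{proof}
For $\widehat{B}$ this is Lemma~\ref{cross}. Since $X$ is a Cantor set and $\Gamma$ is finitely generated, $B$ is generated by its unit and finitely many selfadjoint elements $b_1,\ldots,b_k$. After affine changes we may assume that their spectra are pairwise disjoint subsets of $(0,1)$. Let $h\in M_k(B)$ be the diagonal matrix with entries $b_j$, and let $s$ be the cyclic permutation matrix. Functional calculus recovers $h$ and the diagonal matrix units from $\exp(ih)$. So the unitaries $\exp(ih)$ and $s$ generate $M_k(B)$, which is therefore a quotient of $C^*(\F_2)$. Now apply Lemma~\ref{sat} to the representations of $C^*(\F_2)$ obtained from $\operatorname{id}_{M_k}\otimes\,\sigma_x$.
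\end{proof}

\begin{Thm}\label{rigid}
Assume \textup{(ME)} and let $A$ be nuclear. No measurable subset of $\widehat{A}$ is isomorphic to $X/\Gamma$. Consequently, none is isomorphic to $\widehat{B}$ or to the unitary dual of $\F_2$.
\end{Thm}
\begin{proof}
Suppose $\Phi$ is an isomorphism of $X/\Gamma$ onto a measurable subset of $\widehat{A}$, and put $\Psi(x,y)=\Phi(\Gamma(x,y))$. Fix $x\in X_1$. The function $\Psi(x,\cdot)$ is one-to-one, since $\Gamma$ acts freely on $X_1$. It sends each Borel set $W\subset X_2$ to a measurable set, since $\Gamma(\{x\}\times W)$ is Borel. Therefore the set
$$
L=\{\pi\in\Irr(A)\colon[\pi]=\Psi(x,y)\text{ for some }y\in X_2\}
$$
is Borel, and the assignment $\pi\mapsto y$ is a well defined Borel surjection of $L$ onto $X_2$. By (DS2) it has a $\mu_2$-measurable right inverse, which is a lifting of $\Psi(x,\cdot)$. In the same way each $\Psi(\cdot,y)$ has a $\mu_1$-measurable lifting.

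Let $g\colon X\to\Irr(A)$ be given by Theorem~\ref{lift}. By point (B) of that theorem and Proposition~\ref{kazhdan}, there is $\pi$ such that $g(x,y)\equiv\pi$ almost everywhere. The points $x$ for which this holds for almost all $y$ form a conull Borel set, which must meet the set in point (A). For $x$ in the intersection, $\Psi(x,\cdot)$ is almost everywhere constant. This is impossible, because it is one-to-one and $\mu_2$ is nonatomic. The last claim follows from Lemma~\ref{free}.
\end{proof}

\begin{Thm}\label{main}
Each of the following statements is true under \textup{CH} and false under \textup{(ME)}. Hence, if \textup{ZFC} is consistent, each is independent of \textup{ZFC}.
\begin{enumerate}[\upshape(I)]
\item Dixmier's statement \textup{(D)}.
\item All separable $C^*$-algebras not of type I have isomorphic spectra.
\item The spectra of $B$ and of the CAR algebra are isomorphic.
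\item The unitary duals of $\F_2$ and of the discrete Heisenberg group are isomorphic.
\item The unitary dual of $\F_2$ is isomorphic to $\R/\Q$.
\end{enumerate}
\end{Thm}
\begin{proof}
The algebra $B$ and the CAR algebra are simple and not of type I. The two groups are not virtually abelian, so they are not of type I \cite{thoma}. Thus under CH all five statements follow from Theorem~\ref{regular}.

The CAR algebra and the $C^*$-algebra of the Heisenberg group are nuclear. So is $C_0(\R)\rtimes_r\Q$, with $\Q$ discrete, and its spectrum contains a measurable copy of $\R/\Q$ by Lemma~\ref{cross}. Under (ME), Theorem~\ref{rigid} therefore refutes (III), (IV) and (V), and with (III) also (I) and (II). Finally, CH is consistent relative to ZFC by G\"odel's theorem, and (ME) by Carlson's \cite{car}.
\end{proof}

\begin{Cor}\label{nolift}
Under \textup{CH} there is an isomorphism of $\widehat{B}$ onto the spectrum of the CAR algebra, but no such isomorphism is induced by a Borel map of representations.
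\end{Cor}
\begin{proof}
Such a Borel map, composed with $x\mapsto\sigma_x$, would satisfy the assumptions of Proposition~\ref{kazhdan} and would take values in each class on a countable set only.
\end{proof}

\section{Concluding remarks}

\textbf{A.} By Corollary~\ref{nolift}, one cannot prove in ZFC that two spectra are isomorphic only if some Borel isomorphism of the spaces of representations preserves unitary equivalence. The two conditions are identified in a remark following Problem~8 of \cite{far}, and they should be kept apart. This does not affect the results of \cite{far} or \cite{lup} on Borel reducibility.
\vspace{0.3cm}

\textbf{B.} CH can be forced without adding reals, and such a forcing changes neither the spectra nor their $\sigma$-algebras. So in any model of ZFC two nonstandard spectra become isomorphic in an extension with the same reals. In particular, no invariant which is unchanged by such extensions can tell them apart.
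\vspace{0.3cm}

\textbf{C.} Our arguments say nothing about models in which both CH and (ME) fail. We leave open the following.
\begin{quote}
\textbf{Question.} \textit{Is \textup{(D)} consistent with the negation of \textup{CH}? Is it refuted by the proper forcing axiom?}
\end{quote}

\end{document}
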